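\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conditionA}{A\kern-0.1mm}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\geq{\geqslant}
\def\leq{\leqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ee}{\varepsilon}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A uniform spectral gap and local limit theorems]
{A uniform spectral gap for the principal series and local limit theorems at exponentially small scales for random walks on the general linear group}
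\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Zariski dense random walk with an exponential moment on a real reductive group, we prove that the transfer operators twisted by the irreducible unitary representations of $MA$ have a uniform spectral gap. The group need not be split, and no density, discreteness or arithmeticity is assumed. As an application, we show that the norm and the spectral radius of a strongly irreducible, non-conformal product of random matrices satisfy the local limit theorem on intervals of length $e^{-cn}$, without proximality. The same holds for the coefficients when the Zariski closure has no compact factor, in particular in the proximal case.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and objectives}
Fix $d\geq2$ and a probability measure $\mu$ on $GL(d,\R)$. Let $g_1,g_2,\ldots$ be independent with law $\mu$, and put $G_n=g_n\cdots g_1$. We write $\Gamma_\mu$ for the closed semigroup generated by the support of $\mu$, $\varrho(g)$ for the spectral radius of $g$, and $N(g)=\max\{\|g\|,\|g^{-1}\|\}$. For a line $x=\R v$ of $\R^d$ and a line $y=\R f$ of the dual space, let $\delta(y,x)=|\langle f,v\rangle|/(|f||v|)$. The length of an interval $I$ is $|I|$.

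Suppose that $\mu$ has an exponential moment and that $\Gamma_\mu$ is strongly irreducible and proximal. Grama, Quint and Xiao \cite{GQX20} proved that, for each fixed bounded interval $I$,
\begin{equation}\label{eq-old}
\PP\big(\log|\langle f,G_nv\rangle|-n\lambda\in I\big)\sim\frac{|I|}{\sigma\sqrt{2\pi n}},
\end{equation}
where $\lambda$ is the Lyapunov exponent and $\sigma^2$ the asymptotic variance. The corresponding result for $\log|G_nv|$ goes back to Le Page \cite{LeP82}. Further local limit theorems and Berry--Esseen bounds are in Benoist and Quint \cite{BQ16}, Dinh, Kaufmann and Wu \cite{DKW21a,DKW21b}, and Cai, Shao, Xiao and Zhang \cite{CSXZ26}. This theory leaves two questions.

The first is the scale down to which \eqref{eq-old} holds. A finitely supported walk on $\R$ takes polynomially many values at time $n$. A product of matrices takes exponentially many, so one may hope for intervals of length $e^{-cn}$. This requires a spectral gap for the transfer operators which is uniform in the frequency. Li \cite{Li22} obtained such a gap, by means of sum-product estimates, when the Zariski closure of $\Gamma_\mu$ is a connected \emph{split} semisimple group. He mentions the local limit theorem with exponentially shrinking targets in that setting as work in progress with Sert.

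The second question is the role of proximality. Without it, $G_n$ is close to a matrix of rank $r>1$ which contains a random rotation, and the norms and the coefficients depend on this rotation. It takes values in the compact factor $M$ of a minimal parabolic subgroup $MAU$ of the Zariski closure. Its qualitative behaviour is already delicate. Grama, Quint and Xiao recently proved a non-arithmeticity property of complex eigenvalues \cite{GQX26a} in order to obtain a local limit theorem for the operator norm \cite{GQX26b}. To reach exponentially small scales, one has to control all the representations of $MA$ at once.

We address both questions. Theorem \ref{Thm-gap} gives a spectral gap which is uniform over the irreducible unitary representations of $MA$, for every real reductive group. Theorem \ref{Thm-LLT} deduces the local limit theorem on all intervals of length at least $e^{-cn}$ for the norms and the spectral radius. Its only algebraic hypotheses are strong irreducibility and a non-conformality condition which cannot be removed. It also covers the coefficients, under a condition weaker than proximality. For this we extend to non-proximal walks the regularity estimate on which the proof of \eqref{eq-old} rests (Theorem \ref{Thm-reg}).

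Uniform gaps that include a compact group are known for compact extensions of hyperbolic systems \cite{Dol02}, for frame flows of convex cocompact hyperbolic manifolds \cite{SW21} and for conformal systems in the plane \cite{ARW}. In higher rank, see \cite{CS24} for Anosov subgroups and characters of $A$. In our setting $\Gamma_\mu$ may be dense, the contraction is neither uniform nor conformal, and the stationary measure need not be doubling. We keep the exponential moment throughout, and we make no claim under weaker moments.

\subsection{Idea of the proof of the spectral gap}
Let $\tau$ be a representation of $MA$ of size $T$. After $C\log T$ steps, the transfer operator is close to an integral operator between the two flag varieties. By the Cauchy--Schwarz inequality, it then suffices to show that $\tau$, evaluated at a random $MA$-valued cross ratio, has a mean of size $T^{-\ee}$. For characters, this reduction is in the spirit of Li \cite{Li22} and of Bourgain and Dyatlov \cite{BD17}.

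We contract the cross ratio by the walk, up to a stopping time adapted to the size of $\tau$ along each simple root. Its logarithm then becomes a sum of Lie brackets $[X_\alpha,Y_{-\alpha}]$. The images of these brackets under $d\tau$ are still large, but they almost commute. Coherent states, as in \cite{Sim80}, replace them by scalars, with an error that does not involve $\dim\tau$.

What remains is an average, over a non-concentrated set of frequencies, of the Fourier transform of a projection of the stationary measure. We show that this transform is small outside a sparse set. Statements of this kind are due to Kaufman \cite{Kau84} and Tsujii \cite{Tsu15} for self-similar measures, and to Khalil \cite{Kha23} under non-concentration assumptions at most scales. Their combination with an averaging over frequencies is the strategy of \cite{Kha23,BKS24}. Our proof uses a martingale identity, a majorant in the manner of Dolgopyat \cite{Dol98}, and a counting argument of Erd\H{o}s--Kahane type. No sum-product theorem is needed.

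\section{Main results}

Let $H_\mu$ be the Zariski closure of $\Gamma_\mu$ in $GL(d,\R)$, and $G$ its identity component for the Zariski topology. We use the following conditions.

\begin{conditionA}[Strong irreducibility]
The semigroup $\Gamma_\mu$ preserves no finite union of proper non-zero subspaces of $\R^d$.
\end{conditionA}

\begin{conditionA}[Exponential moment]
We have $\int N(g)^s\mu(dg)<\infty$ for some $s>0$.
\end{conditionA}

\begin{conditionA}[Non-conformality]
The image of $\Gamma_\mu$ in $PGL(d,\R)$ is not relatively compact.
\end{conditionA}

\begin{conditionA}[No compact factor]
The group $G$ has no non-trivial compact connected normal subgroup.
\end{conditionA}

Under \textbf{A1}, the group $G$ is reductive and irreducible, and proximality implies \textbf{A3} and \textbf{A4}. Indeed, a compact connected normal subgroup acts trivially on the highest weight line, and its space of fixed vectors is $G$-invariant. Non-proximal examples satisfying \textbf{A3} and \textbf{A4} are given by $SL(k,\C)$ acting on $\R^{2k}$ and $SL(k,\mathbb H)$ acting on $\R^{4k}$, for $k\geq2$.

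Under \textbf{A1}--\textbf{A3}, the variables $(\log\|G_n\|-n\lambda)/\sqrt n$ converge in law to a centred Gaussian with variance $\sigma^2>0$, see \cite[Chapter 14]{BQ16}. In the next two theorems the norms on vectors and on matrices are arbitrary, $|v|=|f|=1$, and $S_n$ stands for any one of
\begin{equation}\label{eq-Sn}
\log\|G_n\|,\qquad \log|G_nv|,\qquad \log\varrho(G_n),\qquad \log|\langle f,G_nv\rangle|.
\end{equation}

\begin{theorem}\label{Thm-LLT}
Assume \textbf{A1}, \textbf{A2}, \textbf{A3}, and also \textbf{A4} in the case of the coefficients. There is $c>0$ such that, as $n\to\infty$, uniformly in $v$, $f$ and in all bounded intervals $I$ with $|I|\geq e^{-cn}$,
\[
\PP(S_n-n\lambda\in I)=\frac1{\sigma\sqrt{2\pi n}}\int_Ie^{-\frac{s^2}{2\sigma^2n}}\,ds+o\Big(\frac{|I|}{\sqrt n}\Big).
\]
\end{theorem}

If $\mu$ has finite support, $S_n$ takes at most $e^{Cn}$ values, so the scale is optimal up to the value of $c$. If moreover \textbf{A3} fails, then $\log\varrho(G_n)$ takes polynomially many values and the conclusion is false. The theorem relies on the following Cram\'er-type bound, in which we set $e^{itS_n}=0$ when $S_n=-\infty$.

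\begin{theorem}\label{Thm-char}
Under the assumptions of Theorem \ref{Thm-LLT}, for each $t_0>0$ there are $C,c>0$ such that, for all $n\geq1$, $|t|\geq t_0$, and all unit $v$ and $f$,
\[
|\E e^{itS_n}|\leq C(1+|t|)^Ce^{-cn}.
\]
\end{theorem}

The next estimate is \cite[Lemma 14.11]{BQ16} in the proximal case. For non-proximal walks on $SL(d,\mathbb Z)$, related bounds were obtained by He and de Saxc\'e \cite{HS22} from expansion in finite quotients.

\begin{theorem}\label{Thm-reg}
Assume \textbf{A1}--\textbf{A4}. There are $C,c>0$ such that, for all $x$, $y$ and $1\leq k\leq n$,
\[
\PP\big(\delta(y,G_nx)\leq e^{-k}\big)\leq Ce^{-ck}.
\]
\end{theorem}

\begin{example}
Let $g_1=h\otimes R^{\pm1}$ act on $\R^2\otimes\R^2$. Here $h$ has a finitely supported Zariski dense law in $SL(2,\R)$, $R$ is an irrational rotation, and the sign is symmetric and independent of $h$. Conditions \textbf{A1}--\textbf{A3} hold. For even $n$, some entries of $G_n$ vanish with probability at least $c/\sqrt n$. Thus Theorem \ref{Thm-reg} fails without \textbf{A4}. We do not know whether Theorem \ref{Thm-LLT} for the coefficients needs \textbf{A4}.
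\end{example}

We now state the result from which the others are derived. From here until the end of Section \ref{sec-gap}, $G\subset GL(d,\R)$ is the group of real points of any Zariski connected reductive group. We choose the Euclidean structure so that $G$ is stable under transposition, and give its Lie algebra $\mf g$ the Hilbert--Schmidt norm. Let $G=KAU$ be an Iwasawa decomposition, with $K=G\cap O(d)$, $A=\exp\mf a$ diagonal and $U$ upper unipotent. Let $M$ be the centralizer of $A$ in $K$, let $Z=MA$, and let $U^-$ be the transpose of $U$. The Lie algebras of $Z$, $U$, $U^-$ are $\mf z$, $\mf u$, $\mf u^-$. Let $\mf g_1$ be the sum of the non-compact simple ideals of $\mf g$, and put $\mf z_1=\mf z\cap\mf g_1$ and $\mf a_1=\mf a\cap\mf g_1$.

An irreducible unitary representation $(\tau,\mathcal H)$ of $Z$ is finite dimensional. Its \emph{size} is
\[
|\tau|=\sup\{\|d\tau(W)\|:\ W\in\mf z_1,\ |W|\leq1\}.
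\]
For $\gamma\in(0,1)$, let $\mathscr B_\tau$ be the space of continuous maps $\varphi:G\to\mathcal H$ such that $\varphi(xzu)=\tau(z)^{-1}\varphi(x)$ for $z\in Z$, $u\in U$, and whose norm $\|\varphi\|_\gamma=\|\varphi\|_\infty+[\varphi]_\gamma$ is finite, where
\[
[\varphi]_\gamma=\sup_{x\in K,\ Y\in\mf u^-\setminus\{0\}}\frac{|\varphi(xe^Y)-\varphi(x)|}{|Y|^\gamma}.
\]
These are the H\"older vectors of the principal series induced from $\tau$, without normalizing factor. For a measurable weight $\varpi:G\to\C$ with $|\varpi|\leq1$, put
\begin{equation}\label{eq-P}
P\varphi(x)=\int_G\varpi(g)\varphi(gx)\,\mu(dg).
\end{equation}
The main case is $\varpi=1$. Other weights will serve to treat disconnected groups.

\begin{theorem}\label{Thm-gap}
Assume that $\Gamma_\mu$ is Zariski dense in $G$ and that \textbf{A2} holds. For every small enough $\gamma>0$ and every $t_0>0$, there are $C,c>0$ such that
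\[
\|P^n\|_{\mathscr B_\tau\to\mathscr B_\tau}\leq C(1+|\tau|)^2e^{-cn}
\]
for all $n\geq1$, all weights $\varpi$, and all irreducible unitary representations $\tau$ of $MA$ with $|\tau|\geq t_0$.
\end{theorem}

For a split semisimple group, $\varpi=1$ and $\tau$ a character of $A$, the uniform gap is due to Li \cite[Theorem 1.4]{Li22}. At the other extreme, taking $\tau$ trivial on $A$ gives the exponential equidistribution of the rotational part of $G_n$. Here is a concrete instance.

\begin{corollary}\label{Cor-arg}
Let $\mu$ be a probability measure on $SL(d,\C)$ with an exponential moment. Assume that $\Gamma_\mu$ is Zariski dense in $SL(d,\C)$, viewed as a real algebraic group. Let $z_1,\ldots,z_d$ be the eigenvalues of $G_n$, ordered by decreasing modulus. There are $C,c>0$ such that, for every product of arcs $B\subset(\R/2\pi\mathbb Z)^{d-1}$,
\[
\Big|\PP\big((\arg z_1,\ldots,\arg z_{d-1})\in B\big)-\frac{\mathrm{vol}(B)}{(2\pi)^{d-1}}\Big|\leq Ce^{-cn}.
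\]
\end{corollary}

\section{Auxiliary statements}

In Sections 3--5 we work under the assumptions of Theorem \ref{Thm-gap}, and we may suppose $\mf g_1\neq0$. The constants $C,c>0$ may change from line to line. They never depend on $\tau$ or $\varpi$.

\subsection{Coordinates on the flag variety}
For the structure theory used here, see \cite{Kna02} and \cite[Chapter 6]{BQ16}. Let $\Pi$ be the set of simple restricted roots, and $\mf g_\beta$ the root spaces. We write $a^\beta=e^{\beta(\log a)}$ for $a\in A$. For $\alpha\in\Pi$, put $\mf z_\alpha=[\mf g_\alpha,\mf g_{-\alpha}]$. This subspace of $\mf z$ is $\Ad(M)$-invariant.

For $S\subset\Pi$, the subalgebra $\mf g_S$ generated by the $\mf g_{\pm\alpha}$, $\alpha\in S$, is the sum of $\mf z_S=\sum_{\alpha\in S}\mf z_\alpha$ and of the root spaces $\mf g_\beta$ with $\beta$ in the span of $S$. In particular $\mf g_\Pi=\mf g_1$ and $\mf z_\Pi=\mf z_1$. Let $G_1$ be the connected Lie subgroup with Lie algebra $\mf g_1$. It is normal and contains $U$ and $U^-$. The group $Z_1=Z\cap G_1$ equals $M_1\times\exp\mf a_1$, where $M_1=M\cap G_1$ is compact. We denote the identity component of $M_1$ by $M_1^0$.

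The flag varieties are $\mathcal F=G/ZU=K/M$, with base point $\xi_0$, and $\mathcal F^*=U^-Z\backslash G=M\backslash K$. They carry $K$-invariant Riemannian distances $\mathbf d$. An element of the open cell $U^-ZU$ is written uniquely as
\[
g=e^{Y(g)}\,b(g)\,e^{X(g)},\qquad Y(g)\in\mf u^-,\quad b(g)\in Z,\quad X(g)\in\mf u.
\]
Then $Y$ is a function on an open subset of $\mathcal F$, and $X$ is a function on an open subset of $\mathcal F^*$. Moreover $b(g)\in Z_1$ if $g\in G_1$. Let $\bar X$ and $\bar Y$ be the projections of $X$ and $Y$ on $E^{\pm}=\bigoplus_{\alpha\in\Pi}\mf g_{\pm\alpha}$. The maps $\bar X:U\to E^+$ and $\bar Y:U^-\to E^-$ are group homomorphisms.

There is an irreducible proximal representation $V_0$ of $G$, with a $K$-invariant norm and a unit highest weight vector $e_0$, such that $g\xi_0\mapsto\R ge_0$ embeds $\mathcal F$ in $\PP(V_0)$. Let $f_0$ be the coordinate along $e_0$, and put $\delta(k\xi_0)=|f_0(ke_0)|$ for $k\in K$. The map $Y$ is an algebraic isomorphism from the affine chart $\{\delta>0\}$ of $\mathcal F$ onto $\mf u^-$. Therefore
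\begin{equation}\label{eq-rational}
Y(g)=q(ge_0)/f_0(ge_0)^j
\end{equation}
for some $j\geq1$ and some homogeneous polynomial map $q:V_0\to\mf u^-$ of degree $j$.

\subsection{Contraction and regularity}
We recall two estimates, valid for every strongly irreducible proximal walk with an exponential moment. For each small $\gamma>0$, and for all lines $x,x',y$ and $s>0$,
\begin{align}
\E\,\mathbf d(G_nx,G_nx')^\gamma&\leq Ce^{-cn}\,\mathbf d(x,x')^\gamma,\label{eq-contr}\\
\PP\big(\delta(y,G_nx)\leq s\big)&\leq C(s^c+e^{-cn}).\label{eq-reg}
\end{align}
The first is due to Le Page \cite{LeP82}, see also \cite[Chapter V]{BL85}. The second is \cite[Lemma 14.11]{BQ16}. As $n\to\infty$, it gives Guivarc'h's H\"older regularity of the stationary measure.

Both estimates apply to every irreducible proximal representation of $G$. Indeed, $\Gamma_\mu$ is strongly irreducible in it because $G$ is Zariski connected, and it is proximal by \cite{GM89}. In particular \eqref{eq-contr} holds on $\mathcal F$ and, by transposition, for the right action on $\mathcal F^*$. Let $\nu$ and $\nu^*$ be the unique stationary measures of these two actions. We lift $\nu^*$ to a left $M$-invariant measure on $K$.

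\begin{lemma}\label{Lem-reg}
For all $k\in K$, $s\in\R$, $\ee>0$ and every unit linear form $p$ on $E^-$,
\[
\nu\{\xi:|Y(k\xi)|\geq1/\ee\}+\nu\{\xi:|p(\bar Y(k\xi))-s|\leq\ee\}\leq C\ee^c.
\]
For all $h\in G$ and every unit linear form $p$ on $E^+$,
\[
\nu^*\{y:|X(yh)|\geq1/\ee\}+\nu^*\{y:|p(\bar X(yh))-s|\leq\ee\}\leq CN(h)^C\ee^c.
\]
The functions appearing here are defined almost everywhere.
\end{lemma}

\begin{proof}
The tail bound for $Y$ follows from \eqref{eq-rational} and \eqref{eq-reg}. The span of $G\,e_0^{\otimes j}$ is an irreducible proximal representation. The polynomial $p(\bar q)-sf_0^j$ defines a linear form on it. The norm of this form is bounded below uniformly in $p$ and $s$, because $p(\bar Y)$ is never constant. On the vectors $ke_0$, $k\in K$, its absolute value is at most $|p(\bar Y(k))-s|$. The regularity of the stationary measure in this representation now gives the first assertion.

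For $h\in K$, the second assertion follows by transposition. In general, write $h=kau$ with $N(a)\leq N(h)$ and $N(u)\leq N(h)^2$. Then $e^{X(yh)}=a^{-1}e^{X(yk)}au$, so that $\bar X(yh)=\Ad(a^{-1})\bar X(yk)+\bar X(u)$. The assertion follows.
\end{proof}

For $y\in K$, we consider the decomposition
\begin{equation}\label{eq-Iw}
y\,g_1\cdots g_k=u_ka_ky_k,\qquad u_k\in U^-,\quad a_k\in A,\quad y_k\in K.
\end{equation}
The pair $(a_k^{-1}a_{k+1},y_{k+1})$ depends only on $(y_k,g_{k+1})$, and $(a_k^{-1}a_{k+1})^{\pm\alpha}\leq N(g_{k+1})^2$. Moreover,
\begin{equation}\label{eq-affine}
e^{Y(yg_1\cdots g_k\xi)}=u_k\,e^{\Ad(a_k)Y(y_k\xi)}.
\end{equation}
Put $\vartheta(a)=\max_{\alpha\in\Pi}a^{-\alpha}$. In the frames given by $y$ and $y_k$, the differential of the right action of $g_1\cdots g_k$ on $\mathcal F^*$ has the numbers $a_k^{-\alpha}$ among its eigenvalues. Hence \eqref{eq-contr} and Fatou's lemma give $\rho\in(0,1)$ such that, uniformly in $y$,
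\begin{equation}\label{eq-theta}
\E\,\vartheta(a_k)^\gamma\leq C\rho^{2k}.
\end{equation}
We fix $\gamma\leq1/2$ so small that \eqref{eq-contr} and \eqref{eq-theta} hold, that $\E N(g_1)^{2\gamma}<\infty$, and that $\sup_{k\in K}\int|Y(k\xi)|^\gamma\nu(d\xi)<\infty$.

\subsection{Expansion of the cross ratio}
Let $\tau$ be an irreducible unitary representation of $Z_1$, and define $|\tau|$ as before. Let $T_\alpha$ be the norm of the restriction of $d\tau$ to $\mf z_\alpha$, so that $c|\tau|\leq\max_\alpha T_\alpha\leq|\tau|$. For $a\in A$, put
\[
D(a)=\max_{\alpha\in\Pi}T_\alpha a^{-\alpha}.
\]

\begin{lemma}\label{Lem-exp}
Let $L\geq1$, $X\in\mf u$ and $Y\in\mf u^-$, with $|X|,|Y|\leq L$. If $L^2\vartheta(a)\leq c$, then $b(e^Xe^{\Ad(a)Y})=e^W$ for some $W\in\mf z_1$ satisfying
\[
|W|\leq CL^2\vartheta(a),\qquad\|d\tau(W)\|\leq CL^2D(a),\qquad\|d\tau(W-W_0)\|\leq CL^4D(a)\vartheta(a),
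\]
where $W_0=\sum_{\alpha\in\Pi}a^{-\alpha}[X_\alpha,Y_{-\alpha}]$.
\end{lemma}

\begin{proof}
The map $F(X,Y)=\log b(e^Xe^Y)$ is analytic near $0$, and it is invariant under the simultaneous action of $A$ on $X$ and $Y$. So in each monomial of its Taylor series, the factor in $X$ has some weight $\beta\in\sum_\alpha\mathbb N\alpha$ and the factor in $Y$ has weight $-\beta$. Let $F_\beta$ be the sum of the terms with a given $\beta$, and let $|\beta|$ be the height of $\beta$. We have $F_0=0$ and $F_\alpha=[X_\alpha,Y_{-\alpha}]$ for $\alpha\in\Pi$. The degree of $F_\beta$ is at most $2|\beta|$, so the Cauchy estimates give $|F_\beta(X,Y)|\leq(CL)^{2|\beta|}$.

Let $S\subset\Pi$ be the support of $\beta$. The polynomial $F_\beta$ involves only the components of $X$ and $Y$ in $\mf g_S$. For small $X,Y\in\mf g_S$, we have $F(X,Y)\in\mf g_S\cap\mf z=\mf z_S$. Hence $F_\beta$ takes its values in $\mf z_S$, and
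\[
a^{-\beta}\|d\tau(F_\beta(X,Y))\|\leq Ca^{-\beta}(CL)^{2|\beta|}\max_{\alpha\in S}T_\alpha\leq CD(a)\,\vartheta(a)^{|\beta|-1}(CL)^{2|\beta|}.
\]
Conjugation by $a^{-1/2}$ shows that we may take
\[
W=F\big(\Ad(a^{-1/2})X,\Ad(a^{1/2})Y\big)=\sum_\beta a^{-\beta}F_\beta(X,Y),
\]
since both arguments of $F$ have norm at most $L\vartheta(a)^{1/2}$. The three bounds follow by summing geometric series.
\end{proof}

\subsection{Coherent states}
The next lemma replaces $\tau$ by a family of scalar phases.

\begin{lemma}\label{Lem-coh}
Let $(\tau,\mathcal H)$ be an irreducible unitary representation of $Z_1$. There are a measure space $\Omega$, a linear isometry $J:\mathcal H\to L^2(\Omega)$, and linear forms $\zeta_\omega$ on $\mf z_1$, $\omega\in\Omega$, with the following properties.
\begin{enumerate}
\item We have $|\zeta_\omega(W)|\leq\|d\tau(W)\|$, and the restriction of $\zeta_\omega$ to $\mf z_\alpha$ has norm $T_\alpha$.
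\item For $W\in\mf z_1$ and $w\in\mathcal H$,
\[
\big\|J\tau(e^W)w-e^{i\zeta_{\cdot}(W)}Jw\big\|_{L^2(\Omega)}\leq C\big(|W|\,\|d\tau(W)\|\big)^{1/2}|w|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The irreducible components of the restriction of $\tau$ to $M_1^0\times\exp\mf a_1$ are conjugate under $M_1$, so they all have the same numbers $T_\alpha$. By taking a disjoint union of measure spaces, we may assume that $M_1^0$ acts irreducibly. Let $e$ be a unit highest weight vector of $M_1^0$, and define $\Lambda$ by $i\Lambda(W)=\langle d\tau(W)e,e\rangle$. Let $\Omega=M_1^0$ with its Haar probability measure, and put
\[
Jw(m)=(\dim\mathcal H)^{1/2}\langle w,\tau(m)e\rangle,\qquad\zeta_m=\Lambda\circ\Ad(m^{-1}).
\]
By Schur's orthogonality relations, $J$ is an isometry. The weights lie in the convex hull of the Weyl orbit of the highest weight, so $\|d\tau(W)\|=\max_m|\zeta_m(W)|$. This gives (1), because $\Ad(m)$ is an isometry of $\mf z_\alpha$.

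Fix root vectors $e_{\pm\beta}$ in the complexified Lie algebra of $M_1^0$. For $W'\in\mf z_1$,
\[
d\tau(W')e=i\Lambda(W')e+\sum_{\beta>0}c_\beta(W')\,d\tau(e_{-\beta})e,
\]
where $c_\beta$ is the coordinate along $e_{-\beta}$. We apply this to $W'=\Ad(m^{-1})W$ and use Schur's relations for each term. This yields
\begin{equation}\label{eq-coh}
\big\|J\,d\tau(W)w-i\zeta_\cdot(W)Jw\big\|\leq|w|\sum_{\beta>0}\sup_m|c_\beta(\Ad(m)W)|\;|d\tau(e_{-\beta})e|.
\end{equation}
Let $\mf s$ be the compact simple ideal of $\mf z_1$ to which $\beta$ belongs. Let $W_{\mf s}$ be the component of $W$ in $\mf s$, and $T_{\mf s}$ the norm of $d\tau$ on $\mf s$. The supremum in \eqref{eq-coh} is at most $C|W_{\mf s}|$. Since $d\tau(e_\beta)e=0$,
\[
|d\tau(e_{-\beta})e|^2\leq C|\langle d\tau([e_\beta,e_{-\beta}])e,e\rangle|\leq CT_{\mf s}.
\]
The seminorm $\|d\tau(\cdot)\|$ is $\Ad(M_1^0)$-invariant. By Burnside's theorem, the linear span of $\Ad(M_1^0)$ contains all the endomorphisms of $\mf s$, extended by $0$ on the other ideals. Therefore $|W_{\mf s}|T_{\mf s}\leq C\|d\tau(W)\|$, and the right-hand side of \eqref{eq-coh} is at most $C(|W|\,\|d\tau(W)\|)^{1/2}|w|$. To obtain (2), integrate over $[0,1]$ the derivative of $s\mapsto e^{i(1-s)\zeta_\cdot(W)}J\tau(e^{sW})w$.
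\end{proof}

\section{Properties of the stationary measure}

\subsection{Decay of the Fourier transform on average}
For $y\in K$ and a linear form $p$ on $E^-$, let
\[
\Phi(y,p)=\int_{\mathcal F}e^{ip(\bar Y(y\xi))}\,\nu(d\xi).
\]

\begin{proposition}\label{Prop-flat}
For every $\beta>0$ there are $C,\ee>0$ with the following property. Let $D\geq2$, and let $\mf m$ be a measure of mass at most $1$ on $\{|p|\leq D\}$. Assume that every set of diameter at most $1$ has $\mf m$-measure at most $D^{-\beta}$. Then, for all $y\in K$,
\[
\int|\Phi(y,p)|^2\,\mf m(dp)\leq CD^{-\ee}.
\]
\end{proposition}

\begin{proof}
\textit{Step 1: a martingale.} Let $\xi_\infty$ be Furstenberg's limit point. Its conditional law given $g_1,\ldots,g_k$ is $g_1\cdots g_k\nu$. Put $V=\bar Y(y\xi_\infty)$ and
\[
M_k(p)=\E\big(e^{ip(V)}\mid g_1,\ldots,g_k\big),\qquad d_k(p)=M_k(p)-M_{k-1}(p).
\]
With the notation \eqref{eq-Iw}, let $p_k=p\circ\Ad(a_k)$. Then $(y_k,p_k)$ is a Markov chain, whose transition operator we denote by $Q$. By \eqref{eq-affine}, we have $|M_k(p)|=|\Phi(y_k,p_k)|$. Since $1-|\Phi(y,p)|^2\leq C|p|^\gamma$, it follows from \eqref{eq-theta} that
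\begin{equation}\label{eq-dk}
\E|d_{k+1}(p)|^2\leq\E\big|e^{ip(V)}-M_k(p)\big|^2=\E\big(1-|M_k(p)|^2\big)\leq C\rho^{2k}|p|^\gamma.
\end{equation}
In particular $M_k(p)\to e^{ip(V)}$ in $L^2$. By the orthogonality of martingale increments,
\begin{equation}\label{eq-product}
\Phi(y,p+p')=\Phi(y,p)\Phi(y,p')+\sum_{k\geq1}\E\big(d_k(p)d_k(p')\big).
\end{equation}

\textit{Step 2: a sparse set.} Let $F=|\Phi|^2$, and define the majorant
\[
F^*=(1-\rho)\sum_{k\geq0}\rho^kQ^kF=F+\sum_{k\geq1}\rho^k\,\E|d_k|^2.
\]
Then $F\leq F^*\leq1$. Let $R>1$, to be chosen in Step 4, and put $\mathcal E=\{F^*<(1+\eta)F\}$. We claim that, if $\eta=\eta(R)>0$ is small enough, then
\begin{equation}\label{eq-sparse}
(y,p)\in\mathcal E\ \text{ and }\ (y,p+p')\in\mathcal E\quad\Longrightarrow\quad|p'|\notin[1,R].
\end{equation}
By Lemma \ref{Lem-reg}, the law of $p'(\bar Y(y\xi))$ has no atom when $p'\neq0$. The function $\Phi$ is continuous, by dominated convergence. So there is $c_R>0$ such that $|\Phi(y,p')|\leq1-c_R$ for all $y$ and $1\leq|p'|\leq R$. For such $p'$ and $(y,p)\in\mathcal E$, we get from \eqref{eq-product}, \eqref{eq-dk} and the Cauchy--Schwarz inequality
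\begin{align*}
|\Phi(y,p+p')|&\leq(1-c_R)|\Phi(y,p)|+\Big(\sum_k\rho^k\E|d_k(p)|^2\Big)^{1/2}\Big(\sum_k\rho^{-k}\E|d_k(p')|^2\Big)^{1/2}\\
&\leq\big(1-c_R+C(\eta R^\gamma)^{1/2}\big)|\Phi(y,p)|.
\end{align*}
As $\Phi\neq0$ on $\mathcal E$, this is strictly less than $|\Phi(y,p)|$ for small $\eta$. If $(y,p+p')$ were also in $\mathcal E$, the reverse strict inequality would hold by symmetry. This proves \eqref{eq-sparse}.

\textit{Step 3: the gain outside $\mathcal E$.} The identity $F^*=(1-\rho)F+\rho QF^*$ gives $F^*\leq QF^*$ everywhere. Outside $\mathcal E$, it gives $F^*\leq\kappa\,QF^*$, with $\kappa=\rho(1+\eta)/(\rho+\eta)<1$. By iteration,
\begin{equation}\label{eq-gain}
F(y,p)\leq\E\,\kappa^{\#\mathcal I(p)},\qquad\text{where }\ \mathcal I(p)=\{0\leq k<n:\ (y_k,p_k)\notin\mathcal E\}.
\end{equation}

\textit{Step 4: counting.} Take $n=\lceil B\log D\rceil$. By \eqref{eq-theta}, we can fix $B$, independently of $R$, so that $\vartheta(a_n)\leq1/(2D)$ outside an event of probability $C/D$. Fix a trajectory with $\vartheta(a_n)\leq1/(2D)$ and a set $\mathcal I\subset\{0,\ldots,n-1\}$. Let
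\[
\Sigma_k=\{p_k:\ |p|\leq D,\ \mathcal I(p)=\mathcal I\}.
\]
We partition the sets $\Sigma_k$ into pieces of diameter at most $1$, by descending induction. For $\Sigma_n$, one piece is enough. A piece of $\Sigma_{k+1}$ corresponds to a subset of $\Sigma_k$ of diameter at most $L_k=N(g_{k+1})^2$. If $k\notin\mathcal I$ and $L_k\leq R$, this subset has diameter at most $1$, by \eqref{eq-sparse}. Otherwise we cut it into at most $(CL_k)^e$ pieces, where $e=\dim E^-$. The number of pieces of $\Sigma_0$ is thus at most
\[
(CR)^{e\,\#\mathcal I}\,\Xi,\qquad\text{where }\ \Xi=\prod_{k<n,\ L_k>R}(CL_k)^e.
\]
Fix $s>0$ with $\E L_0^{es}<\infty$. The $L_k$ are independent and identically distributed, so $(\E\,\Xi^s)^{1/n}$ does not depend on $n$ and tends to $1$ as $R\to\infty$. We choose $R$, independently of $D$, so that $\E\,\Xi^s\leq D^{s\beta/8}$. Then $\Xi\leq D^{\beta/4}$ outside an event of probability $D^{-s\beta/8}$. Next we choose $\ee_1>0$ so small that
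\[
\sum_{\#\mathcal I\leq\ee_1n}(CR)^{e\,\#\mathcal I}\leq CD^{\beta/4}.
\]
Outside the two exceptional events, we obtain $\mf m\{p:\#\mathcal I(p)\leq\ee_1n\}\leq CD^{-\beta/2}$. By \eqref{eq-gain} and Fubini's theorem,
\[
\int F(y,p)\,\mf m(dp)\leq\kappa^{\ee_1n}+CD^{-\beta/2}+CD^{-1}+D^{-s\beta/8}.\qedhere
\]
\end{proof}

\subsection{Oscillation of the cross ratio}
For a finite dimensional unitary representation $\tau$ of $Z_1$, define
\begin{gather*}
I_\tau(y,y')=\int_{\mathcal F}\tau\big(b(e^{X(y'y^{-1})}e^{Y(y\xi)})\big)\,\nu(d\xi),\\
\Theta(\tau)=\sup_{y\in K,\ |w|=1}\ \int_K|I_\tau(y,y')w|^2\,\nu^*(dy').
\end{gather*}
We have $\Theta\leq1$, and the value of $\Theta$ on a direct sum is its maximum on the summands. It is essential that $w$ is fixed before the integration in $y'$: we do not estimate the operator norm of $I_\tau(y,y')$.

\begin{proposition}\label{Prop-osc}
For every $t_0>0$ there is $\ee\in(0,1)$ such that $\Theta(\tau)\leq(1+|\tau|)^{-\ee}$ for every irreducible unitary representation $\tau$ of $Z_1$ with $|\tau|\geq t_0$.
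\end{proposition}

\begin{proof}
Put $T=|\tau|$, and fix $y\in K$ and a unit vector $w$. In Steps 1--3 we assume that $T$ is large and prove that $\Theta(\tau)\leq CT^{-c}$. An event is called \emph{rare} if its probability is at most $CT^{-c}$.

\textit{Step 1: a stopping time.} By \textbf{A2} and Markov's inequality, there is $c_1>0$ such that, with $k_1=\lfloor c_1\log T\rfloor$, the event $\prod_{j\leq k_1}N(g_j)^2>T^{1/2}$ is rare. Outside it, $D(a_k)\geq cT^{1/2}$ for all $k\leq k_1$. By \eqref{eq-theta}, there are $c_0\in(0,1/2)$ and $B>0$ such that, with $k_2=\lceil B\log T\rceil$, outside a rare event
\[
\vartheta(a_k)\leq T^{-c_0}\ \text{ for all }k\geq k_1,\qquad\vartheta(a_{k_2})\leq T^{-1}.
\]
Put $D=T^{c_0/2}$. Outside a rare event, $N(g_j)^2\leq D^{1/2}$ for all $j\leq k_2$.

Let $k$ be the minimum of $k_2$ and of the first time $j$ at which $D(a_j)\leq D$. Write $g=g_1\cdots g_k$ and $(u,a,\tilde y)=(u_k,a_k,y_k)$. Since $k$ is a bounded stopping time, $\E(g\nu)=\nu$. Let $L=D^\eta$, where $\eta\in(0,1/8]$ is a small constant fixed below. Outside a rare event,
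\begin{equation}\label{eq-good}
D^{1/2}\leq D(a)\leq D,\qquad\vartheta(a)\leq D^{-2},\qquad N(u)\leq L^\eta.
\end{equation}
Only the last inequality remains to be explained. Let $\xi$ have law $\nu$ and be independent of the walk. By \eqref{eq-affine}, $u=e^{Y(yg\xi)}e^{-\Ad(a)Y(\tilde y\xi)}$. The point $g\xi$ has law $\nu$, and $\Ad(a)$ contracts $\mf u^-$ when $\vartheta(a)\leq1$. So Lemma \ref{Lem-reg} bounds both factors.

Put $h=y^{-1}u$ and $X'=X(y'h)$. For $\nu^*$-almost every $y'$, we have $e^{X(y'y^{-1})}u\in U^-ze^{X'}$ for some $z\in Z_1$. By \eqref{eq-affine},
\[
b\big(e^{X(y'y^{-1})}e^{Y(yg\xi)}\big)=z\,b\big(e^{X'}e^{\Ad(a)Y(\tilde y\xi)}\big).
\]
The unitary operator $\tau(z)$ does not depend on $\xi$. So $\E(g\nu)=\nu$ and Jensen's inequality give
\begin{equation}\label{eq-Jensen}
\int|I_\tau(y,y')w|^2\nu^*(dy')\leq\E\int\Big|\int\tau\big(b(e^{X'}e^{\Ad(a)Y(\tilde y\xi)})\big)w\,\nu(d\xi)\Big|^2\nu^*(dy').
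\end{equation}
We now fix a trajectory satisfying \eqref{eq-good}. Note that $a$, $\tilde y$ and $h$ do not depend on $y'$.

\textit{Step 2: reduction to scalar phases.} By Lemma \ref{Lem-reg}, if $\eta$ is small, the sets $\{y':|X'|>L\}$ and $\{\xi:|Y(\tilde y\xi)|>L\}$ have measure at most $CL^{-c}$. Take $J$ and $\zeta_\omega$ from Lemma \ref{Lem-coh}, and define linear forms on $E^-$ by
\[
p_{\omega,X'}(\bar Y)=\sum_{\alpha\in\Pi}a^{-\alpha}\zeta_\omega([X'_\alpha,Y_{-\alpha}]).
\]
For $|X'|,|Y|\leq L$, Lemmas \ref{Lem-exp} and \ref{Lem-coh} together with \eqref{eq-good} give
\[
\big\|J\tau\big(b(e^{X'}e^{\Ad(a)Y})\big)w-e^{ip_{\cdot,X'}(\bar Y)}Jw\big\|\leq CL^2D^{-1/2}+CL^4D^{-1}\leq CD^{-1/4}.
\]
Since $J$ is an isometry, the integral in $y'$ on the right of \eqref{eq-Jensen} is at most
\begin{equation}\label{eq-scalar}
CT^{-c}+\int_\Omega\Big(\int_{|X'|\leq L}|\Phi(\tilde y,p_{\omega,X'})|^2\,\nu^*(dy')\Big)|Jw(\omega)|^2\,d\omega.
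\end{equation}

\textit{Step 3: the frequencies are not concentrated.} Fix $\omega$. Let $\mf m$ be the image under $y'\mapsto p_{\omega,X'}$ of the restriction of $\nu^*$ to $\{|X'|\leq L\}$. It is carried by the ball of radius $CLD\leq D^2$. Choose $\alpha$ with $T_\alpha a^{-\alpha}=D(a)$. The form $\zeta_\omega$ has norm $T_\alpha$ on $[\mf g_\alpha,\mf g_{-\alpha}]$. Hence, for some unit vector $Y_0\in\mf g_{-\alpha}$, the linear form $\bar X'\mapsto p_{\omega,X'}(Y_0)$ on $E^+$ has norm at least $cD(a)\geq cD^{1/2}$.

By Lemma \ref{Lem-reg}, a set of diameter at most $1$ has $\mf m$-measure at most $CL^{C\eta}D^{-c/2}$. Here $C$ and $c$ do not depend on $\eta$, so for small $\eta$ and large $T$ this is at most $D^{-c/4}$. Proposition \ref{Prop-flat}, applied with $D^2$ in place of $D$, bounds the inner integral in \eqref{eq-scalar} by $CT^{-c}$. Thus $\Theta(\tau)\leq CT^{-c}$. We fix $T_0>t_0$ and $\ee_0>0$ such that $\Theta(\tau)\leq(1+|\tau|)^{-\ee_0}$ whenever $|\tau|>T_0$.

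\textit{Step 4: bounded sizes.} A representation with $t_0\leq|\tau|\leq T_0$ is the product of one of finitely many representations of $M_1$ with a character of $\exp\mf a_1$ lying in a compact set. By dominated convergence, $\int|I_\tau(y,y')w|^2\nu^*(dy')$ is continuous in this character, in $y$ and in $w$. It therefore suffices to show that it is never equal to $1$.

Suppose that it equals $1$. Then, for almost every $y'$, the unit vector averaged in $I_\tau(y,y')w$ is almost surely independent of $\xi$. The same is then true for $\tau^{\otimes j}$ and $w^{\otimes j}$, for every $j\geq1$. By Step 3, the vector $w^{\otimes j}$ is orthogonal to all the irreducible components of size greater than $T_0$.

Let $W\in\mf z_1$ be a unit vector. The spectral measure of $w^{\otimes j}$ for $-i\,d\tau^{\otimes j}(W)$ is thus carried by $[-T_0,T_0]$. It is the $j$-th convolution power of the spectral measure of $w$ for $-i\,d\tau(W)$. As $j$ is arbitrary, $d\tau(W)w=0$. The vectors killed by $d\tau(\mf z_1)$ form a $Z_1$-invariant subspace, so $|\tau|=0$ by irreducibility. This is a contradiction.
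\end{proof}

\section{Proof of Theorem \ref{Thm-gap}}\label{sec-gap}

Let $\tau$ be an irreducible unitary representation of $Z$, with $T=|\tau|\geq t_0$. The irreducible components of its restriction to the normal subgroup $Z_1$ are conjugate under $M$, so they all have size $T$. Hence $\Theta(\tau)\leq(1+T)^{-\ee}$, by Proposition \ref{Prop-osc}.

\begin{lemma}\label{Lem-LY}
For $\varphi\in\mathscr B_\tau$, $g\in G$, $x\in K$ and $Y\in\mf u^-$,
\begin{equation}\label{eq-point}
|\varphi(gxe^Y)-\varphi(gx)|\leq C[\varphi]_\gamma\,\mathbf d(gxe^Y\xi_0,gx\xi_0)^\gamma+C\big((1+T)N(g)^2|Y|\big)^\gamma\|\varphi\|_\infty.
\end{equation}
Consequently there is $C_1\geq1$ such that, for all $n$,
\begin{equation}\label{eq-LY}
[P^n\varphi]_\gamma\leq C_1e^{-cn}[\varphi]_\gamma+C_1(1+T)^\gamma\|\varphi\|_\infty.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $N(g)^2|Y|$ is small, since otherwise \eqref{eq-point} is trivial. Write $gx=x's$ with $x'\in K$ and $s\in AU$, so that $gxe^Y=x'e^{\Ad(s)Y}s$. The vector $\Ad(s)Y$ lies in $\mf g_1$ and has norm at most $N(g)^2|Y|$. Hence $e^{\Ad(s)Y}\in e^{Y'}e^WU$, where $Y'\in\mf u^-$ and $W\in\mf z_1$ satisfy
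\[
|Y'|\leq C\,\mathbf d(gxe^Y\xi_0,gx\xi_0),\qquad|W|\leq CN(g)^2|Y|.
\]
The left-hand side of \eqref{eq-point} equals $|\tau(e^{-W})\varphi(x'e^{Y'})-\varphi(x')|$, and $\|\tau(e^{-W})-1\|\leq2(T|W|)^\gamma$. This proves \eqref{eq-point}.

Taking $g=G_n$ and using \eqref{eq-contr}, we get
\[
[P^n\varphi]_\gamma\leq Ce^{-cn}[\varphi]_\gamma+C^n(1+T)^\gamma\|\varphi\|_\infty.
\]
Fix $n$ with $Ce^{-cn}\leq1/2$ and iterate. Since $\|P\varphi\|_\infty\leq\|\varphi\|_\infty$, this gives \eqref{eq-LY}.
\end{proof}

For $\varphi\in\mathscr B_\tau$, the modulus $|\varphi|$ is a $\gamma$-H\"older function on $\mathcal F$, of norm at most $C\|\varphi\|_\gamma$.

\begin{lemma}\label{Lem-L1}
For $\varphi\in\mathscr B_\tau$ and $n\geq1$,
\[
\int_{\mathcal F}|P^n\varphi|\,d\nu\leq\Theta(\tau)^{1/4}\|\varphi\|_\infty+C(1+T)e^{-cn}\|\varphi\|_\gamma.
\]
\end{lemma}

\begin{proof}
Let $y_0\in K$ have law $\nu^*$ and be independent of the walk. Write $y_0G_n=uay$, with $u\in U^-$, $a\in A$ and $y\in K$. By stationarity, the class $My$ has law $\nu^*$. The map $\varphi_0=\varphi(y_0^{-1}\,\cdot)$ has the same norms as $\varphi$. For $x\in K$, almost surely $b(y_0G_nx)=a\,b(yx)$, and so
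\[
\varphi(G_nx)=\tau(b(yx))^{-1}\tau(a)^{-1}\varphi_0\big(e^{Y(y_0G_nx)}\big).
\]
By \eqref{eq-contr}, outside an event of exponentially small probability, the points $y_0G_nx\xi_0$ and $y_0G_n\xi_0$ are at distance at most $e^{-c_2n}$, for some $c_2>0$. For any fixed $\ee_2>0$, by \eqref{eq-reg}, we may also assume that $\delta\geq e^{-\ee_2n}$ at both points. Choose $\ee_2$ small in terms of $c_2$. Then \eqref{eq-rational}, and \eqref{eq-point} applied with $g=e^{Y(y_0G_n)}$, give
\[
\big|\varphi_0(e^{Y(y_0G_nx)})-\varphi_0(e^{Y(y_0G_n)})\big|\leq C(1+T)e^{-cn}\|\varphi\|_\gamma.
\]
The random vector $w=\varpi(g_1)\cdots\varpi(g_n)\,\tau(a)^{-1}\varphi_0(e^{Y(y_0G_n)})$ does not depend on $x$, and $|w|\leq\|\varphi\|_\infty$. We have shown that, uniformly in $x\in K$,
\[
P^n\varphi(x)=\E\big[\tau(b(yx))^{-1}w\big]+O\big((1+T)e^{-cn}\|\varphi\|_\gamma\big).
\]
Let $(y',w')$ be an independent copy of $(y,w)$. From $y'x=(y'y^{-1})(yx)$, we get
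\[
b(y'x)\,b(yx)^{-1}=b(y'y^{-1})\,b\big(e^{X(y'y^{-1})}e^{Y(yx)}\big).
\]
The operator $I_\tau(y,y')$ depends on $y'$ only through $My'$. Therefore
\[
\int\big|\E[\tau(b(yx))^{-1}w]\big|^2\,\nu(dx)=\E\big\langle\tau(b(y'y^{-1}))I_\tau(y,y')w,\,w'\big\rangle\leq\Theta(\tau)^{1/2}\|\varphi\|_\infty^2,
\]
where the last inequality is obtained by conditioning on $(y,w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-gap}]
We use the norm
\[
\|\varphi\|'=\max\Big\{\|\varphi\|_\infty,\ \frac{[\varphi]_\gamma}{4C_1(1+T)}\Big\}.
\]
By \eqref{eq-LY}, the powers of $P$ are bounded for this norm, uniformly in $\tau$. Let $\|\varphi\|'\leq1$. We have $|P^{2n}\varphi(x)|\leq\E|P^n\varphi(G_nx)|$. So \eqref{eq-contr} and Lemma \ref{Lem-L1} give
\[
\|P^{2n}\varphi\|_\infty\leq\int|P^n\varphi|\,d\nu+Ce^{-cn}\|P^n\varphi\|_\gamma\leq(1+T)^{-\ee/4}+C(1+T)^2e^{-cn}.
\]
By \eqref{eq-LY}, and since $\gamma\leq1/2$, the same bound holds for $\|P^{2n}\varphi\|'$. Take $n=\lceil B\log(2+T)\rceil$, with $B$ large in terms of $t_0$. Then $\|P^{2n}\|'\leq(1+T)^{-\ee/8}$. For $T\geq t_0$, the ratio $\log(1+T)/n$ is bounded below. Euclidean division by $2n$ thus gives
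\[
\|P^k\|'\leq C(1+T)^{\ee/8}e^{-ck},\qquad k\geq1.
\]
Returning to the norm $\|\cdot\|_\gamma$ costs a factor $C(1+T)$.
\end{proof}

We shall use the theorem in the following scalar form.

\begin{corollary}\label{Cor-scalar}
Let $t_0>0$ and $\theta\in\mf a^*$. Let $\psi:G\to\C$ satisfy $\psi(xau)=e^{i\theta(\log a)}\psi(x)$ for $a\in A$ and $u\in U$, and let $\|\psi\|_K$ be its $\gamma$-H\"older norm on $K$. Assume that the restriction of $\theta$ to $\mf a_1$ has norm at least $t_0$, or that $\int_{M_1^0}\psi(xm)\,dm=0$ for all $x$. Then
\[
\|P^n\psi\|_\infty\leq C(1+|\theta|)^3e^{-cn}\|\psi\|_K,
\]
where $C$ and $c$ do not depend on $\theta$, $\psi$ or $\varpi$.
\end{corollary}

\begin{proof}
For an irreducible representation $\tau_0$ of $M$, put $\varphi_{\tau_0}(x)=\int_M\psi(xm)\tau_0(m)\,dm$. The columns of this matrix belong to $\mathscr B_\tau$, where $\tau=\tau_0\otimes e^{-i\theta}$, and have norm at most $C(1+|\theta|)\|\psi\|_K$. In the first case, $|\tau|\geq t_0$. In the second case, $\varphi_{\tau_0}=0$ unless $\tau_0$ is non-trivial on $M_1^0$, and then $|\tau|\geq c$.

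Let $h(m)=\sum_{\tau_0}\dim\tau_0\,\tr(c_{\tau_0}\tau_0(m))$ be a standard smooth approximation of the identity on $M$, at scale $s\in(0,1)$. Its derivatives of any fixed order are bounded by a power of $1/s$, so
\[
\sum_{\tau_0}(\dim\tau_0)^2(1+\|d\tau_0\|)^2\|c_{\tau_0}\|\leq Cs^{-C}.
\]
The function $\int\psi(xm)h(m)\,dm=\sum\dim\tau_0\,\tr(c_{\tau_0}\varphi_{\tau_0}(x))$ is uniformly within $Cs^\gamma\|\psi\|_K$ of $\psi$. By Theorem \ref{Thm-gap},
\[
\|P^n\psi\|_\infty\leq C\big(s^\gamma+s^{-C}(1+|\theta|)^3e^{-cn}\big)\|\psi\|_K.
\]
It remains to take $s=e^{-cn/(2C)}$.
\end{proof}

\section{Proof of Theorems \ref{Thm-char} and \ref{Thm-reg} and of Corollary \ref{Cor-arg}}

\subsection{Preliminary reductions}\label{sec-red}
Assume \textbf{A1}--\textbf{A3}, and let $G$ again be the identity component of $H_\mu$. We compute with the Euclidean structure adapted to $G$. The norms in \eqref{eq-Sn} differ from the Euclidean ones by bounded factors, which our arguments allow for. We call an event \emph{negligible} if its probability is at most $Ce^{-cn}$, uniformly in $v$ and $f$.

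Let $\chi$ be the highest restricted weight of $\R^d$, let $V_\chi$ be its weight space, and let $r=\dim V_\chi$. Let $\pi$ be the orthogonal projection on $V_\chi$. Then $au\pi=a^\chi\pi$ for $a\in A$ and $u\in U$. By \textbf{A3}, the weight $\chi$ does not vanish on $\mf a_1$, and $r<d$. Since $\R^d$ is irreducible under $\mf g$, the Poincar\'e--Birkhoff--Witt theorem shows that $V_\chi$ is irreducible under the identity component $M^0$ of $M$.

Let $e_\chi$ be a unit vector of the line $\wedge^rV_\chi$, and let $V'$ be the span of $Ge_\chi$ in $\wedge^r\R^d$. The group $H_\mu$ preserves $V'$, because the minimal parabolic subgroups of $G$ are conjugate. Denote by $g'$ the action of $g\in H_\mu$ on $V'$. This representation is strongly irreducible and proximal, it has dimension at least $2$, and
\begin{equation}\label{eq-wedge}
C^{-1}\|g\|^r\leq\|g'\|\leq C\|g\|^r,\qquad\text{hence}\qquad\varrho(g')=\varrho(g)^r.
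\end{equation}

We use the large deviation estimates for norms and for the Cartan projection, and the regularity of the Lyapunov vector, see \cite[Chapters 10, 13 and 14]{BQ16}. They have two consequences. First, for each $\ee>0$, outside a negligible event,
\begin{equation}\label{eq-LD1}
|G_nv|\geq e^{-\ee n}\|G_n\|\,|v|.
\end{equation}
Second, let $m=\lfloor n/2\rfloor$, and write $G_m=hkal$. Here $h$ belongs to a fixed finite set of representatives of $H_\mu/G$ containing the identity, and $kal$ is a Cartan decomposition in $G$. There is $c_0>0$ such that, outside a negligible event, $\vartheta(a)\leq e^{-c_0n}$, and therefore
\begin{equation}\label{eq-LD2}
a^{-\chi}G_m=hk\pi l+O(e^{-c_0n}).
\end{equation}
Throughout this section we put $g=G_nG_m^{-1}$, which is independent of $G_m$.

To pass from $G$ to $H_\mu$, let $0=n_0<n_1<\cdots$ be the successive times at which the walk lies in $G$. The variable $n_1$ has an exponential moment. The sequence $(G_{n_j})$ is a random walk on $G$, whose law is Zariski dense and satisfies \textbf{A2}, see \cite[Chapter 5]{BQ16}. There is $c_1>0$ such that the event of fewer than $c_1n$ returns before time $n$ is negligible. For any $\ee'>0$, so is the event that the product of the steps after the last return has $N(\cdot)>e^{\ee'n}$. By the Markov property, for every bounded measurable function $\Psi$,
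\begin{equation}\label{eq-induce}
\E\Psi(G_n)=\sum_{c_1n\leq j\leq n}\ \sum_{q=0}^n\E\big[\mathbf 1_{\{n_j=n-q\}}\Psi_q(G_{n_j})\big]+O(e^{-cn}\|\Psi\|_\infty),
\end{equation}
where $\Psi_q(x)=\E[\Psi(G_qx);\ n_1>q,\ N(G_q)\leq e^{\ee'n}]$.

\subsection{Proof of Theorem \ref{Thm-reg}}
Condition \textbf{A4} means that $M^0=M_1^0$. Suppose first that $H_\mu=G$. Let $x=\R v$ and $y=\R f$, with unit $v$ and $f$. Apply \eqref{eq-LD2}, and apply \eqref{eq-LD1} with a small $\ee$ to $G_m$ and then to $g$. Outside a negligible event, the vector $v_0=\pi lv/|\pi lv|$ is well defined, and $G_nx$ is within $Ce^{-c_0n/2}$ of the line $\R gkv_0$. This line equals $\R k'v_0$, where $k'\in K$ is defined by $gk\in k'AU$.

We condition on $G_m$. Let $s=e^{-\ee_1n}$, with $\ee_1<\min\{c_0,1\}/2$ small. Choose a function $\psi:K\to[0,1]$ with Lipschitz norm at most $C/s$, which equals $1$ where $|f(k'v_0)|\leq2s$ and $0$ where $|f(k'v_0)|\geq3s$. Extend it to a right $AU$-invariant function on $G$, and let $\bar\psi$ be its right average over $M^0$. Corollary \ref{Cor-scalar}, applied to $\psi-\bar\psi$, gives
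\[
\E\psi(gk)\leq\E\bar\psi(gk)+Cs^{-1}e^{-cn}.
\]
The functions $m'\mapsto f(k'm'v_0)$ belong to a fixed finite dimensional space of analytic functions on the compact connected group $M^0$. The non-zero elements of such a space vanish to bounded order. So they satisfy the classical sublevel estimate: the set $\{|F|\leq t\|F\|_\infty\}$ has measure at most $Ct^c$. As $V_\chi$ is irreducible under $M^0$, the supremum norm of our function is at least $c|f\circ k'\pi|$. Hence
\[
\bar\psi(k')\leq C\big(s/|f\circ k'\pi|\big)^c.
\]
Now $|f\circ k'\pi|$ is the norm of the interior product of $f$ with the unit vector $k'e_\chi\in V'$. By irreducibility, the interior product with $f$ is non-zero on $V'$, and by compactness its norm is bounded below. Applying \eqref{eq-reg} in $V'$ to one of its coordinates, we see that the event $|f\circ k'\pi|\leq s^{1/2}$ is negligible. Altogether, for small $\ee_1$, the event $\delta(y,G_nx)\leq e^{-\ee_1n}$ is negligible.

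In general, apply \eqref{eq-induce}, with $\ee'=1/4$, to the indicator function of the set of $h\in H_\mu$ with $\delta(y,hx)\leq e^{-n}$. We have $\delta(y,G_qx')\geq N(G_q)^{-2}\delta(G_q^*y,x')$. So each term is at most $\sup_{y'}\PP(\delta(y',G_{n_j}x)\leq e^{-n/2})$, which is at most $Ce^{-cj}$ by the connected case. This proves the theorem for $k=n$. For $k<n$, condition on $G_{n-k}$. \qed

\subsection{Proof of Theorem \ref{Thm-char}}
We take $\gamma\leq1/d$. A function $\Psi$ on the non-zero $d\times d$ matrices has \emph{degree $it$} if $\Psi(sx)=s^{it}\Psi(x)$ for all $s>0$. We denote by $\|\Psi\|$ its $\gamma$-H\"older norm on the unit sphere.

\begin{lemma}\label{Lem-hom}
Assume \textbf{A1}--\textbf{A3}, and let $t_0>0$. If $\Psi$ has degree $it$ with $|t|\geq t_0$, then
\[
|\E\Psi(G_n)|\leq C(1+|t|)^Ce^{-cn}\|\Psi\|.
\]
\end{lemma}

\begin{proof}
Suppose first that $H_\mu=G$. We prove the bound with an additional factor $\varpi(g_1)\cdots\varpi(g_n)$ in the expectation. By \eqref{eq-LD1}, outside a negligible event, $\|gk\pi\|\geq e^{-c_0n/2}\|g\|$. Together with \eqref{eq-LD2}, this gives
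\[
\Psi(G_n)=(a^\chi)^{it}\,\Psi(gk\pi l)+O\big((1+|t|)e^{-cn}\|\Psi\|\big).
\]
The function $\psi(x)=\Psi(x\pi l)$ satisfies the assumptions of Corollary \ref{Cor-scalar}, with $\theta=t\chi$. Given $g_1,\ldots,g_m$, the weighted expectation of the main term has modulus at most $|P^{n-m}\psi(k)|$. The bound follows.

In general, we use \eqref{eq-induce}. The function $\Psi_q$ has degree $it$, and its norm is at most $C(1+|t|)e^{2\ee'n}\|\Psi\|$. Write
\[
\mathbf 1_{\{n_j=n-q\}}=\int_0^1e^{2\pi is(n_j-n+q)}\,ds.
\]
For each $s$, apply the connected case to the walk $(G_{n_j})$, with the weight $\varpi(x)=\E(e^{2\pi isn_1}\mid G_{n_1}=x)$. Each term of \eqref{eq-induce} is then at most $C(1+|t|)^Ce^{2\ee'n-cj}\|\Psi\|$, where $c$ does not depend on $\ee'$. We conclude by taking $\ee'<cc_1/4$.
\end{proof}

For the spectral radius, \eqref{eq-wedge} allows us to replace $\R^d$ by $V'$. So we assume that $\Gamma_\mu$ is proximal whenever $S_n=\log\varrho(G_n)$. We need a conditional form of a known estimate from \cite[Chapter 14]{BQ16}.

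\begin{lemma}\label{Lem-sp}
Assume \textbf{A1}, \textbf{A2} and proximality. There is $c_2>0$ such that, for $1\leq k\leq c_2n$, outside a negligible event depending only on $G_{n-k}$,
\[
\PP\big(\varrho(G_n)\leq e^{-k}\|G_n\|\ \big|\ g_1,\ldots,g_{n-k}\big)\leq Ce^{-ck}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq-LD2} with $r=1$, outside a negligible event, $G_{n-k}/\|G_{n-k}\|$ is within $Ce^{-c_0n}$ of a matrix $v_1\otimes f_1$, with unit $v_1$ and $f_1$. Put $\tilde g=G_nG_{n-k}^{-1}$. Then
\[
d\,\varrho(G_n)\geq|\tr G_n|\geq\big(|f_1(\tilde gv_1)|-Ce^{-c_0n}\|\tilde g\|\big)\|G_{n-k}\|.
\]
By \eqref{eq-reg} and \eqref{eq-LD1}, we have $|f_1(\tilde gv_1)|\geq e^{-k/2}\|\tilde g\|$ with conditional probability at least $1-Ce^{-ck}$. This proves the lemma for large $k$, with $c_2=\min\{c_0,1/2\}$. For bounded $k$, it suffices to enlarge $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-char}]
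In each case $S_n=\log\mathcal N(G_n)$, where $\mathcal N\geq0$ is positively homogeneous of degree $1$ and is H\"older of exponent $1/d$ on the unit sphere. For every $\ee>0$, the event $\mathcal N(G_n)<e^{-\ee n}\|G_n\|$ is negligible. This is trivial for the matrix norm. In the other three cases, it follows from \eqref{eq-LD1}, Lemma \ref{Lem-sp} and Theorem \ref{Thm-reg} respectively. Outside this event, $e^{itS_n}=\Psi(G_n)$, where
\[
\Psi(x)=\mathcal N(x)^{it}\min\{1,\ e^{\ee n}\mathcal N(x)/\|x\|\}.
\]
This function has degree $it$, and $\|\Psi\|\leq C(1+|t|)e^{\ee n}$. Apply Lemma \ref{Lem-hom}, and take $\ee$ small.
\end{proof}

\subsection{Proof of Corollary \ref{Cor-arg}}
Here $K=SU(d)$, and $M=M_1^0$ is its diagonal torus. For $j<d$, let $\Delta_j$ be the $j$-th leading principal minor. The function $|\Delta_j|^2$ is a coefficient of an irreducible proximal real representation, on Hermitian tensors. Write $G_n=g\,kal$ as above. By \eqref{eq-reg} and \eqref{eq-LD1}, for any $\ee>0$, outside a negligible event, $|\Delta_j(lgk)|\geq e^{-\ee n}\|\wedge^jg\|$.

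The matrix $G_n$ is conjugate to $lgka$, and $\vartheta(a)\leq e^{-c_0n}$ outside a negligible event. So, after division by the positive number $\|\wedge^jg\|\,\|\wedge^ja\|$, the matrix $\wedge^j(lgka)$ is within $e^{-c_0n}$ of a rank one matrix of trace $\Delta_j(lgk)/\|\wedge^jg\|$. For small $\ee$, it follows that
\[
\arg(z_1\cdots z_j)=\arg\Delta_j(lgk)+O(e^{-cn}).
\]
For $p\in\mathbb Z^{d-1}\setminus\{0\}$, consider the right $AU$-invariant function which is given on $K$ by
\[
\psi(x)=\prod_{j<d}e^{ip_j\arg\Delta_j(lx)}\min\{1,\ e^{\ee n}|\Delta_j(lx)|\}.
\]
It transforms under $M$ by a non-trivial character, and $\|\psi\|_K\leq C|p|e^{\ee n}$. For small $\ee$, Corollary \ref{Cor-scalar} gives
\[
\Big|\E\exp\Big(i\sum_{j<d}p_j\arg(z_1\cdots z_j)\Big)\Big|\leq C|p|e^{-cn}.
\]
After a unimodular change of the index $p$, these are the Fourier coefficients of the law of $(\arg z_j)_{j<d}$. The Erd\H{o}s--Tur\'an--Koksma inequality concludes the proof. \qed

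\section{Proof of the local limit theorems}

\subsection{Auxiliary results}
Let $p_n$ be the Gaussian density with mean $n\lambda$ and variance $n\sigma^2$. We say that a sequence $S_n'$ satisfies the \emph{classical local limit theorem} if, for every continuous function $F$ with compact support,
\[
\sup_{s\in\R}\Big|\E F(S_n'-s)-p_n(s)\int F\Big|=o(n^{-1/2}).
\]
This implies $\PP(S_n'\in[s,s+1])\leq Cn^{-1/2}$, and it extends to Schwartz functions $F$. For a strongly irreducible proximal walk with an exponential moment, it holds for $\log|G_nv|$, uniformly in the unit vector $v$. This is Le Page's theorem \cite{LeP82}, see also \cite[Theorem B]{DKW21b}.

Theorem \ref{Thm-char} says nothing about the frequencies close to $0$. The next lemma treats them by comparison.

\begin{lemma}\label{Lem-comp}
Let $S_n$ satisfy the conclusion of Theorem \ref{Thm-char}, and let $S_n'$ satisfy the classical local limit theorem. Assume that there are events $\Omega_n$ of probability $1-o(n^{-1/2})$ on which $S_n$ is finite, and such that, for all $s\in\R$ and all integers $k\geq0$,
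\begin{equation}\label{eq-joint}
\PP\big(\Omega_n,\ S_n'\in[s,s+1],\ k\leq|S_n-S_n'|<k+1\big)\leq C(k+1)^{-3}n^{-1/2}.
\end{equation}
Then $S_n$ satisfies the conclusion of Theorem \ref{Thm-LLT}. If the assumptions are uniform in $v$ and $f$, so is the conclusion.
\end{lemma}

\begin{proof}
Test functions are extended by $0$ at $-\infty$. Let $\psi$ be a Schwartz function whose Fourier transform equals $1$ on $[-1,1]$. For $t_0\in(0,1)$, put $\psi_0(s)=t_0\psi(t_0s)$. If $S_n'-s\in[j,j+1]$ and $|S_n-S_n'|<k+1$, then
\[
|\psi_0(S_n-s)-\psi_0(S_n'-s)|\leq\int_{j-k-1}^{j+k+2}|\psi_0'|.
\]
The sum of these integrals over $j\in\mathbb Z$ is at most $C(k+1)t_0$. Summing over $k$ with \eqref{eq-joint}, we obtain
\begin{equation}\label{eq-low}
\sup_s\big|\E\psi_0(S_n-s)-p_n(s)\big|\leq(Ct_0+o(1))\,n^{-1/2},
\end{equation}
where $C$ does not depend on $t_0$.

Let $C_*,c_*$ be the constants of Theorem \ref{Thm-char} for $|t|\geq1$. Put $c=c_*/(4C_*+4)$ and $Q=e^{2cn}$. Let $I$ be an interval with $|I|\geq e^{-cn}$. Selberg's functions $F^-\leq\mathbf 1_I\leq F^+$ have Fourier transforms supported in $[-Q,Q]$, and satisfy $\int|F^\pm-\mathbf 1_I|\leq C/Q$, see \cite{Vaa85}. In particular $\|F^\pm\|_1\leq2|I|$ for large $n$. By Fourier inversion and Theorem \ref{Thm-char},
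\[
\big|\E F^\pm(S_n)-\E(F^\pm*\psi_0)(S_n)\big|\leq C|I|\int_{t_0\leq|t|\leq Q}|\E e^{itS_n}|\,dt=o\big(|I|n^{-1/2}\big).
\]
By \eqref{eq-low},
\[
\Big|\E(F^\pm*\psi_0)(S_n)-\int_Ip_n\Big|\leq(Ct_0+o(1))\,|I|\,n^{-1/2}.
\]
The probability $\PP(S_n\in I)$ lies between $\E F^-(S_n)$ and $\E F^+(S_n)$. We let $n\to\infty$ and then $t_0\to0$. This is legitimate because $c$ does not depend on $t_0$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm-LLT}}
In each case we apply Lemma \ref{Lem-comp} with a suitable sequence $S_n'$.

\textit{The norms.} Let $S_n$ be $\log\|G_n\|$ or $\log|G_nv|$. We use the notation of Section \ref{sec-red}. Let $e'\in V'$ be a unit vector spanning $\wedge^r(hkV_\chi)$, and put
\[
S_n'=S_m+\frac1r\log|g'e'|.
\]
Write $ghk=\tilde h\tilde k\tilde a\tilde u$, with $\tilde h$ in our finite set of representatives and $\tilde k\tilde a\tilde u\in KAU$. This element acts on $V_\chi$ as $\tilde a^\chi\,\tilde h\tilde k$. So, up to a bounded factor, $g$ multiplies the norm of every vector of $hkV_\chi$ by $|g'e'|^{1/r}$. By \eqref{eq-LD2}, and by \eqref{eq-LD1} applied to $G_m$ and to $g$, we deduce that outside a negligible event
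\begin{equation}\label{eq-bounded}
|S_n-S_n'|\leq C.
\end{equation}

The increment $S_n'-S_m$ is the same for the two choices of $S_n$. Iterating \eqref{eq-bounded} down to a time of order $n^{1/4}$ shows that $\log|G_nv|-\log\|G_n\|=o(\sqrt n)$ in probability, uniformly in $v$. Thus $S_m$ satisfies the central limit theorem, uniformly in $v$. By \eqref{eq-wedge} and Le Page's theorem in $V'$, applied conditionally on $G_m$,
\[
\E F(S_n'-s)=\E\,p_{n-m}(s-S_m)\int F+o(n^{-1/2}).
\]
As functions of $(S_m-m\lambda)/\sqrt m$, the quantities $\sqrt n\,p_{n-m}(s-S_m)$ are uniformly bounded and uniformly Lipschitz. The central limit theorem therefore gives, uniformly in $s$,
\[
\E\,p_{n-m}(s-S_m)=(p_{n-m}*p_m)(s)+o(n^{-1/2})=p_n(s)+o(n^{-1/2}).
\]
So $S_n'$ satisfies the classical local limit theorem, and \eqref{eq-joint} follows from \eqref{eq-bounded}. This proves the theorem for the norms. In particular, they satisfy the classical local limit theorem.

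\textit{The coefficients and the spectral radius.} For $S_n=\log|\langle f,G_nv\rangle|$, take $S_n'=\log|G_nv|$. For $S_n=\log\varrho(G_n)$, where we assume proximality, take $S_n'=\log\|G_n\|$. Let $n$ be large and $1\leq k\leq\sqrt n$. By Theorem \ref{Thm-reg} in the first case, and by Lemma \ref{Lem-sp} in the second, outside a negligible event
\[
\PP\big(|S_n-S_n'|\geq k\ \big|\ g_1,\ldots,g_{n-k}\big)\leq Ce^{-ck}.
\]
In particular, $\Omega_n=\{|S_n-S_n'|<\sqrt n\}$ has probability $1-o(n^{-1/2})$.

Put $R_k=\sum_{n-k<i\leq n}\log N(g_i)$, so that $|S_n'-S_{n-k}'|\leq R_k$. If $S_n'\in[s,s+1]$ and $j\leq R_k<j+1$, then $S_{n-k}'$ lies in a fixed interval of length $2j+3$. This has probability at most $C(j+1)n^{-1/2}$. Conditioning on $g_1,\ldots,g_{n-k}$ and using the Cauchy--Schwarz inequality, we obtain
\begin{align*}
\PP\big(S_n'\in[s,s+1],\ |S_n-S_n'|\geq k\big)
&\leq Ce^{-cn}+\frac{Ce^{-ck/2}}{\sqrt n}\sum_{j\geq0}(j+1)\,\PP(R_k\geq j)^{1/2}\\
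&\leq Ce^{-cn}+\frac{Ck^3e^{-ck/2}}{\sqrt n},
\end{align*}
because $\E R_k^6\leq Ck^6$. This gives \eqref{eq-joint} for $1\leq k\leq\sqrt n$. For $k=0$ it follows from the classical local limit theorem, and for $k>\sqrt n$ the event in \eqref{eq-joint} is empty. Lemma \ref{Lem-comp} completes the proof. \qed

\end{document}
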